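\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\pf{\noindent{\bf Proof.\ \,}}
\def\eop{\hfill$\Box$\medskip}
\def\C{{\bf C}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\OO{{\mathcal O}}
\def\A{{\mathcal A}}
\def\Y{{\mathcal Y}}
\def\K{{\mathcal K}}
\def\m{{\mathfrak m}}
\def\h{{\mathfrak h}}
\def\one{{\bf 1}}
\def\tr{{\rm tr}}
\def\eps{\varepsilon}

\title{Self-Dual Vertex Operator Algebras\\ of Large Minimal Weight and their Bad Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A large minimal weight is shown to force bad reduction of a vertex operator algebra at explicitly given primes. On the other hand, good reduction at a prime $p$ survives every orbifold construction by a finite group of order prime to $p$, and every orbifold construction by a finite subgroup of a torus.

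This gives an obstruction for chains of orbifold constructions of arbitrary length. Suppose that such a chain leads from lattices to a self-dual vertex operator algebra of central charge $c$ and minimal weight $\mu$. If $\mu>2$, each prime divisor of $c$ divides the order of one of the non-toral groups used. If $\mu>4$, the same holds for each prime divisor of $5c+22$. In particular, all iterated neighbours of lattice vertex operator algebras satisfy $\mu\leq 4$, and even $\mu\leq 2$ unless $c$ is a power of $2$. With a finite set of primes, extremal vertex operator algebras can be reached for only finitely many $c$. For large $c$, they require primes exceeding any fixed multiple of~$c$.
\end{abstract}

\section{Introduction}

The minimal weight $\mu(V)$ of a vertex operator algebra $V$ is the smallest positive degree of a Virasoro highest weight vector. H\"ohn proved $\mu(V)\leq [c/24]+1$ for self-dual vertex operator algebras of central charge $c$~\cite{Ho95} and, for $c\neq 23\frac12$, for self-dual superalgebras~\cite{Ho08}. Vertex operator algebras attaining the bound are called extremal. The Moonshine module $V^\natural$ is one of them, and Witten proposed those with $c=24k$ as a description of pure gravity in three dimensions~\cite{Wi07}. Already the existence of a self-dual example with $\mu>2$ is raised as a problem in~\cite{Ho08}.

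The search has concentrated on orbifolds of lattice vertex operator algebras. Gem\"unden and Keller studied $c=48$ and $72$~\cite{GK18,GK19}. Keller, Roberts and Roberts obtained $\mu=4$ for $c=128$ from a $2$-group, provided that its anomaly vanishes~\cite{KRR24}. Ji and Tian found non-chiral theories with gaps $3$ and $4$~\cite{JT26}. In the negative direction, Lin and Pei excluded infinitely many extremal vertex operator algebras under the assumption of the Stolz--Teichner conjecture~\cite{LP23}.

A single orbifold by a group normalizing the Heisenberg subalgebra cannot give $\mu>4$, since that subalgebra contains an ${\rm O}(c)$-invariant highest weight vector of degree $4$. This argument breaks down at the second step, because an orbifold can have unexpected automorphisms. For example, the monster acts on $V^\natural$, and its fixpoint algebra has minimal weight $12$~\cite{HL98}. Moreover, for lattices iteration does reach everything: any two even unimodular lattices of the same rank are joined by a chain of neighbours~\cite{Kn57}. The present paper gives bounds for $\mu$ which hold for all chains, whatever their length and whatever automorphisms appear on the way.

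\medskip

For a set $S$ of primes, let $\K(S)$ be the class of self-dual vertex operator algebras which arise from lattices by tensor products, orbifolds by finite subgroups of tori, and orbifolds by finite groups whose order involves only primes in $S$. Our main result, Theorem~\ref{main}, states that for $V\in\K(S)$
\begin{eqnarray*}
\mu(V)>2 &\Longrightarrow& S \hbox{ contains all prime divisors of } c,\\
\mu(V)>4 &\Longrightarrow& S \hbox{ contains all prime divisors of } 5c+22,
\end{eqnarray*}
with a further condition for each zero of the Kac determinant in degree less than $\mu(V)$. No conjecture is assumed.

In Section~\ref{bad}, we show that a large minimal weight is incompatible with a unimodular integral form at these primes. In Section~\ref{tame}, we prove that orbifolds by finite groups of order prime to $p$, solvable or not, preserve good reduction at $p$. Section~\ref{toral} does the same for subgroups of tori of arbitrary order.

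The final section contains the applications. For the neighbour construction of~\cite{Ho08} one has $\mu\leq 4$, and $\mu\leq 2$ unless $c$ is a power of $2$. Hence no extremal vertex operator algebra with $c\geq 48$, $c\neq 64$, is an iterated neighbour of a lattice vertex operator algebra. For finite $S$, the class $\K(S)$ contains algebras with $\mu>4$ for only finitely many $c$. We also show that the largest bad prime of an extremal vertex operator algebra grows faster than $c$.

\smallskip

Integral forms of lattice vertex operator algebras go back to Borcherds~\cite{Bo86}; see also~\cite{DG12}. The closest predecessor of Section~\ref{tame} is the work of Carnahan~\cite{Ca19}, who constructed self-dual forms of certain cyclic orbifolds of lattice vertex operator algebras after inverting the order of the group. The relation between Kac determinants and the large prime divisors of the order of the monster is visible in~\cite{Ma01,Tu09}. The argument of Section~\ref{bad} is a $p$-adic analogue of the ``$c\to 0$ catastrophe'' of logarithmic conformal field theory~\cite{Cy01}.

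\smallskip

We do not prove that extremal vertex operator algebras of large central charge do not exist. For $c=48$ and $72$, our conditions only say that both primes $2$ and $3$ are needed.

\bigskip

We now fix the terminology and collect the results which will be used.

\smallskip

All vertex operator algebras $V$ are simple, of CFT type and have an invariant bilinear form with $(\one,\one)=1$. We write $\eps(v)=(\one,v)$ and $L_{\pm1}^{(k)}=L_{\pm1}^k/k!$, and $o(v)$ denotes the degree preserving mode of $v$. We call $V$ {\it regular\/} if it is rational and $C_2$-cofinite. A regular $V$ is {\it positive\/} if all other irreducible modules have positive conformal weight, and {\it self-dual\/} if there are no others. For $c>1$, the vacuum module of the Virasoro algebra and the Verma modules of positive weight are irreducible, so $V$ is a direct sum of such modules.

Let $V$ be self-dual and let $G\subset{\rm Aut}(V)$ be a finite group such that $V^G$ is regular and positive. (Regularity is automatic by~\cite{CM16} for solvable $G$, and by~\cite{Mc21b,Ri26} in general.) An {\it orbifold of $V$ by $G$\/} is any self-dual vertex operator algebra which contains $V^G$ and has the same Virasoro element. It is called {\it toral\/} if $G$ consists of automorphisms $e^{2\pi i o(h)}$ with $h$ in one Cartan subalgebra of $V_1$.

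\begin{definition}{\rm
For a set $S$ of primes, $\K(S)$ is the smallest class which contains the vertex operator algebras $V_\Lambda$ of all even unimodular positive definite lattices and is closed under tensor products, toral orbifolds, and orbifolds by groups $G$ such that all prime divisors of $|G|$ lie in $S$.}
\end{definition}

Fix a prime $p$. There is an algebraically closed, spherically complete extension of $\Q_p$ with value group $\R_{>0}$ and residue field $\overline{\bf F}_p$~\cite{Po93}. It has the cardinality of the continuum, so we may identify it with $\C$ as a field. Except in Lemma~\ref{classes}, $|\,\cdot\,|$ denotes the resulting $p$-adic absolute value on $\C$. Let $\OO\supset\m$ be its valuation ring and maximal ideal.

An {\it $\OO$-lattice\/} in a graded vector space with finite dimensional pieces is the $\OO$-span of a homogeneous basis. Every ultrametric norm on a finite dimensional space has an orthogonal basis, and any two have a common one~\cite{BE21}. Thus $\OO$-lattices are the same as unit balls of graded norms $\|\cdot\|$. The {\it gauge\/} of an $\OO$-submodule $N$ which spans the space is the seminorm $x\mapsto\inf\{|t| : x\in tN\}$.

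For $\rho=\exp(\sum_{j>0}a_jt^{j+1}\frac{d}{dt})\,t$ put $R(\lambda\rho)=\lambda^{L_0}\exp(\sum_{j>0}a_jL_j)$. Then $R(\rho\circ\sigma)=R(\rho)R(\sigma)$, and on ordinary and twisted modules one has~\cite{Hu97}
\begin{equation}\label{huang}
R(\rho)Y(v,z)R(\rho)^{-1}=Y(R(\rho_z)v,\rho(z)),\qquad \rho_z(t)=\rho(z+t)-\rho(z).
\end{equation}

\begin{definition}{\rm
A {\it unimodular form\/} of $V$ at $p$ is an $\OO$-lattice $V_\OO$ which contains $\one$ and $\omega$, is closed under all products $u_nv$, and equals its dual lattice. It is {\it good\/} if it is also stable under $R(\rho)$ for all $\rho\in t+t^2\OO[[t]]$. We call $p$ a {\it good prime\/} of $V$ if a good form exists, and a {\it bad prime\/} otherwise.}
\end{definition}

A unimodular form is stable under $L_{-1}^{(k)}$, since $L_{-1}^{(k)}v=v_{-k-1}\one$, and by duality under $L_1^{(k)}$. On a good form, the matrix entries of $R(\rho)$ are polynomials over $\OO$ in the coefficients of $\rho$, because $\OO/\m$ is infinite. Tensor products of good forms are good.

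For an even lattice $\Lambda$, the vectors $e^\alpha$ generate an $\OO$-lattice $V_{\Lambda,\OO}$ in $V_\Lambda$. Each irreducible $V_\Lambda$-module contains an $\OO$-lattice stable under its modes. If $p\nmid\det\Lambda$, then $V_{\Lambda,\OO}$ is a unimodular form~\cite{Bo86,DG12}. It is good by~(\ref{huang}), since the $e^\alpha$ are highest weight vectors.

\section{Minimal weight and bad primes}\label{bad}

For coprime integers $r,s\geq 2$ let $c_{r,s}=1-6(r-s)^2/(rs)$.

\begin{theorem}\label{kac}
Let $V$ be a regular and positive vertex operator algebra of central charge $c>1$ with a unimodular form at $p$.
\begin{itemize}
\item[(a)] If $\mu(V)>2$, then $|c/2|=1$.
\item[(b)] If $\mu(V)>4$ and $p$ is odd, then $|5c+22|=1$.
\item[(c)] If $\mu(V)$ and $p$ are both larger than $N=(r-1)(s-1)$, then $|c-c_{r,s}|\geq 1$.
\end{itemize}
\end{theorem}

\pf (a) We have $|c/2|=|(\omega,\omega)|\leq 1$. Since $V_2=\C\omega$, unimodularity shows that $u=\omega/\sqrt{c/2}$ lies in $V_\OO$. The eigenvalues $2/\sqrt{c/2}$ and $3/\sqrt{c/2}$ of $o(u)$ on $V_2$ and $V_3$ lie in $\OO$. So does their difference, which gives $|c/2|\geq 1$.

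\smallskip

(c) Let $B\subset V_\OO$ be the $\OO$-span of the monomials $L_{-m_1}\cdots L_{-m_l}\one$ with $m_1\geq\cdots\geq m_l\geq 2$. Their Gram determinant in degree $N$ is an integral polynomial in $c/2$ which vanishes at $c=c_{r,s}$ (see~\cite{GoK07}). Suppose that $|c-c_{r,s}|<1$. Then this determinant lies in $\m$. As $\mu(V)>N$, the lattice $B_N$ has the same rank as the unimodular lattice $(V_\OO)_N$. Hence the map
$$B/\m B\longrightarrow V_\OO/\m V_\OO$$
has a nonzero kernel in degree $N$. Choose a nonzero element $\bar v$ of minimal degree $n\leq N$ in the kernel. It is annihilated by all $L_j$ with $j>0$.

Regard the terms of $\bar v$ with the largest number of factors as a commutative polynomial $f$ in variables $x_m=L_{-m}$. On such leading terms, $L_j$ acts as the derivation which sends $x_m$ to $(m+j)x_{m-j}$ for $m-j\geq 2$ and to $0$ otherwise. Let $m$ be the largest index occurring in $f$. If $m\geq 3$, then
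$$L_{m-2}f=(2m-2)\,x_2\,\partial f/\partial x_m,$$
which is nonzero because $p$ is odd and larger than $n$. Therefore $n$ is even and $f$ is a nonzero multiple of $x_2^{n/2}$.

Lift $\bar v$ to $v\in B_n\cap\m V_\OO$. On a highest weight vector of degree $h$, the operator $o(v)$ acts by a scalar $P(h)$ with $P\in\OO[h]$. A monomial with $l$ factors contributes a polynomial of degree at most $l$, which is monic for $L_{-2}^l\one$. Thus $P$ has degree exactly $n/2<p$ modulo $\m$. On the other hand, $v\in\m V_\OO$ implies $P(h)\in\m$ whenever $h$ is the degree of a highest weight vector. By Lemma~\ref{classes} below, $P$ has $p$ distinct zeros modulo $\m$, a contradiction.

\smallskip

(b) For $p=5$ this follows from (a), and for $p>5$ from (c) with $c_{2,5}=-22/5$. Let $p=3$ and suppose that $|5c+22|<1$. The Gram determinant of $B_4$ is $c^2(5c+22)/2$, so there is again a kernel in degree $4$. It lies in the radical of the reduced bilinear form. Since $(L_{-4}\one,L_{-4}\one)=5c$ is a unit, a nonzero element of the kernel involves $L_{-2}^2\one$. The polynomial $P$ has degree $2<3$ modulo $\m$, and we conclude as before. \eop

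\begin{lemma}\label{classes}
Let $V$ be regular and positive with $c>1$. Then every residue class modulo $p$ contains the degree of a Virasoro highest weight vector of $V$.
\end{lemma}

\pf Let $d_h$ be the dimension of the space of highest weight vectors of degree $h>0$. With $q=e^{2\pi i\tau}$ and the character $\chi_V$ one has
$$f(\tau):=\eta(\tau)\chi_V(\tau)=q^{-(c-1)/24}\Bigl(1-q+\sum_{h>0}d_hq^h\Bigr).$$
Put $\kappa=\pi(c-1)/12$. By modular invariance~\cite{Zh96} and positivity, $f(iy)$ is asymptotic to a nonzero multiple of $y^{-1/2}e^{\kappa/y}$ for $y\to 0$. For $p\nmid j$ one gets $f(j/p+iy)=O(y^{-1/2}e^{\kappa/(p^2y)})$. Taking the finite Fourier transform in $j$ shows that the sum of $d_he^{-2\pi hy}$ over any residue class is unbounded. \eop

\section{Orbifolds by groups of order prime to $p$}\label{tame}

\begin{theorem}\label{orb}
Let $p$ be a good prime of a self-dual vertex operator algebra $V$ and assume that $p\nmid |G|$. Then $p$ is a good prime of $V^G$ and of every orbifold of $V$ by $G$.
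\end{theorem}

The proof occupies this section. We first make the form $G$-invariant, then find lattices in the twisted modules, and finally show that these can be scaled so that their sum is closed under products.

\begin{lemma}\label{invariant}
If $V$ has a good form, it has a $G$-invariant one.
\end{lemma}

\pf The norms on $V_n$ form a complete CAT(0) space, the extended Bruhat--Tits building of ${\rm GL}(V_n)$ (see~\cite{BE21}). The geodesic between two norms interpolates linearly the logarithms of the lengths of a common orthogonal basis. Define a new norm on each $V_n$ as the barycenter of the $G$-translates of the given one. It is $G$-invariant. It is self-dual, because duality is an isometry fixing all these translates.

The remaining conditions say that certain vectors, linear maps and bilinear maps, each involving finitely many $V_n$, have norm at most $1$. In orthogonal bases these are linear inequalities for the logarithms of the lengths. Each of them therefore defines a closed convex subset of a finite product of buildings. Such a subset contains the barycenter of any finite set of its points, and barycenters in a product are formed factor by factor. \eop

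We fix an invariant good form $V_\OO$. As $|G|$ is a unit, $V_\OO^G$ is an orthogonal direct summand of $V_\OO$. Thus it is a good form of $V^G$.

An $\OO$-lattice in a twisted module is called {\it admissible\/} if it is stable under all modes of $V_\OO$ and all $L_{\pm1}^{(k)}$. In the next lemma, $V$ need not be self-dual.

\begin{lemma}\label{admissible}
Let $g$ be an automorphism of order prime to $p$ which preserves a good form $V_\OO$. Let $M$ be an irreducible $g$-twisted module with degrees in $\Z_{(p)}$. If the operators $o(v)$, $v\in V_\OO^g$, are bounded on the lowest degree space $M_{\rm top}$, then $M$ has an admissible lattice.
\end{lemma}

\pf These operators form an $\OO$-algebra on $M_{\rm top}$, since Zhu's product has integral coefficients. Hence they preserve an $\OO$-lattice $\Gamma_0\subset M_{\rm top}$. Let $\Gamma$ be the $\OO$-span of the vectors $L_{-1}^{(k)}v_nb$ with $v\in V_\OO$ and $b\in\Gamma_0$.

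Weak associativity expresses $u_mv_nb$ by vectors $(u_iv)_jb$. The conjugation formulas for $e^{zL_{\pm1}}$ move $L_{\pm1}^{(k)}$ past a mode, and the commutation formula of ${\rm sl}_2$ moves $L_1^{(j)}$ past $L_{-1}^{(k)}$. All coefficients in these formulas are integral combinations of products of binomial coefficients with upper entry in $\Z_{(p)}$. So $\Gamma$ is stable under the required operators. It meets $M_{\rm top}$ in $\Gamma_0$.

As $M$ is irreducible, $\Gamma$ spans $M$, and the products of modes mapping a given homogeneous space to $M_{\rm top}$ separate its vectors. Hence $\Gamma$ is bounded in each degree. The unit ball of its gauge is admissible. \eop

\begin{lemma}\label{twisted}
For $g\in G$, the irreducible $g$-twisted module $V(g)$ has an admissible lattice.
\end{lemma}

\pf Let $g$ have order $n$. We use the following facts from~\cite{DLM00} and~\cite{EMS20}, Sections~3 and~5. The degrees of $V(g)$ lie in $n^{-2}\Z$. For $v\in V^g_m$, the function
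$$\eta(\tau)^c\,\tr_V\, g\,o(R(e^t-1)v)\,q^{L_0-c/24}$$
is a modular form of weight $m+c/2$ for $\Gamma(n^2)$. Its transform under $\tau\mapsto-1/\tau$ is the corresponding trace over $V(g)$, without the factor $g$, times a nonzero constant independent of $v$. (Depending on conventions, $g$ is to be replaced here by $g^{-1}$.)

The coordinate $e^t-1$ is not integral, so we pass to an algebraic coordinate on the elliptic curve $\C^\times/q^\Z$. Choose $\ell\geq 3$ prime to $p$ and put $\Theta(u)=(1-u)\prod_{j>0}(1-q^ju)(1-q^ju^{-1})$. For a point $a$ of order $\ell$, let $s_a$ be the constant multiple of the elliptic function $\Theta(u)\Theta(a^2u)/\Theta(au)^2$ with $s_a=(u-1)+O((u-1)^2)$. Write
$$u-1=\psi_a(s_a),\qquad \log u=\varphi_a(s_a).$$
The coefficient of $t^{j+1}$ in $\varphi_a(t)$ is a modular form of weight $j$ for $\Gamma(\ell)$. The substitution $\tau\mapsto-1/\tau$ carries the forms for $a=e^{2\pi i/\ell}$ to those for a point $a'=q^{\pm1/\ell}$. The product for $\Theta$ shows that $\psi_a$ and $\psi_{a'}$ have coefficients in $\OO[[q^{1/\ell}]]$.

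Now let $v\in V_\OO^g$ have degree $m$. Since $R(\psi_a)=R(e^t-1)R(\varphi_a)$, the function
$$F(\tau)=\eta(\tau)^c\,\tr_V\,g\,o(R(\psi_a)v)\,q^{L_0-c/24}$$
is a modular form of weight $m+c/2$ for $\Gamma(n^2\ell)$. Its Fourier coefficients lie in $\OO$ because $V_\OO$ is good. The level is prime to $p$, so by the $q$-expansion principle (\cite{DR73}, VII.3) its coefficients at every cusp lie in $\OO$.

Let $\psi$ be the value of $\psi_{a'}$ at $q=0$. The first coefficient at the cusp $0$ shows that the trace of $o(R(\psi)v)$ on $V(g)_{\rm top}$ is bounded independently of $v$. As $R(\psi)$ maps $V_\OO^g$ onto itself, the algebra $o(V_\OO^g)$ has bounded traces on $V(g)_{\rm top}$. It spans the endomorphism ring of this space, whose trace form is nondegenerate. Hence it is bounded, and Lemma~\ref{admissible} applies. \eop

The next lemma will also be used for simple current extensions, so again $V$ need not be self-dual.

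\begin{lemma}\label{extension}
Let $V_\OO$ be a good form of $V$ and let $H$ be a finite group with unit $e$. Let $\A=\bigoplus_{g\in H}\A^g$ be a module for a subalgebra of $V$ containing $\omega$, with degrees in $\Z_{(p)}$. Let $\Y(a,z)=\sum_na_nz^{-n-1}$ be an intertwining operator $\A\times\A\to\A$ which restricts to the vertex operator on $\A^e=V$. Extend $\eps$ by zero to $\A$ and assume:
\begin{itemize}
\item[(i)] The products map $\A^g\times\A^h$ to $\A^{gh}$ and do not all vanish there. They make each $\A^g$ an irreducible, possibly twisted, $V$-module with an admissible lattice.
\item[(ii)] One has $\Y(a,z)v=e^{zL_{-1}}\Y(v,e^{\pm\pi i}z)a$ for $v\in V$, with one of the two signs, and $|\eps(a_nb)|=|\eps(b_na)|$ for homogeneous $a$, $b$.
\item[(iii)] For homogeneous $a,b,b'$ and every linear form $d$ on a homogeneous space,
$$\sup_{m,n}|d(a_m(b_nb'))|=\sup_{m,n}|d((a_mb)_nb')|.$$
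\end{itemize}
Then there is a unique family of admissible lattices $\Gamma_g\subset\A^g$ such that $\Gamma_e=V_\OO$ and
$$\lambda(g,h):=\sup\{\|a_nb\| : a\in\Gamma_g,\ b\in\Gamma_h,\ n\in\Q\}=1\qquad\hbox{for all }g,h.$$
The sum of the $\Gamma_g$ equals its dual lattice and is stable under $R(\rho)$ for $\rho\in t+t^2\OO[[t]]$.
\end{lemma}

\pf By the symmetries of intertwining operators (\cite{FHL93}, Sections~5.4 and~5.5), $\A$ has a bilinear form which pairs only equal degrees, makes $L_n$ adjoint to $L_{-n}$, and satisfies
\begin{equation}\label{pairing}
\eps(\Y(a,1)b)=(e^{L_1}e^{\pi iL_0}a,\,e^{L_1}b).
\end{equation}
By (iii), the products of $\A^g$ and $\A^h$ span a submodule of $\A^{gh}$, hence all of it. In particular, the pairing between $\A^g$ and $\A^{g^{-1}}$ is nonzero. Its radicals are submodules by (ii) and (iii), so it is nondegenerate.

\smallskip

{\it Step 1: dual lattices.} Let $\Gamma\subset\A^g$ be admissible, with dual $\Gamma^\vee\subset\A^{g^{-1}}$. The operators in~(\ref{pairing}) are automorphisms of both lattices. So for homogeneous $a\in\A^g$ and $a'\in\A^{g^{-1}}$,
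\begin{equation}\label{norms}
\|a\|=\max_{b'\in\Gamma^\vee,\,n}|\eps(a_nb')|,\qquad \|a'\|=\max_{b\in\Gamma,\,n}|\eps(b_na')|.
\end{equation}
By (ii), products of $\Gamma$ with $V_\OO$ in either order lie in $\Gamma$. Apply (iii) to $\eps(a_m(v_na'))$ and to $\eps(v_m(a_na'))$ for $a\in\Gamma$, $a'\in\Gamma^\vee$ and $v\in V_\OO$. Both numbers lie in $\OO$. By~(\ref{norms}) for $\Gamma$ and for $V_\OO$, it follows that $\Gamma^\vee$ is admissible and that $a_na'\in V_\OO$.

\smallskip

{\it Step 2: uniqueness up to scale.} Let $\nu$ be a graded seminorm on $\A^g$ with $\nu(v_nx)\leq\nu(x)$ for all $v\in V_\OO$. We claim that $\nu$ is a multiple of the norm of $\Gamma$. Take homogeneous $a,b$ of norm $1$. By~(\ref{norms}) and (ii) there are a homogeneous $b'\in\Gamma^\vee$ and an $n$ with $b'_nb=\one$. Then $a=a_{-1}(b'_nb)$, so (iii) gives
$$|d(a)|\leq\sup_{i,j}|d((a_ib')_jb)|$$
for every $d$. Here $a_ib'\in V_\OO$ by Step~1. Letting $d$ run through the linear forms bounded by $\nu$, we obtain $\nu(a)\leq\nu(b)$. The claim follows by symmetry.

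\smallskip

{\it Step 3: scaling.} Choose any admissible lattices $\Gamma_g$ with $\Gamma_e=V_\OO$. Then $0<\lambda(g,h)\leq\infty$. Let $N$ be the $\OO$-span of the products of $\Gamma_g$ and $\Gamma_h$. By (iii), Step~2 applies to the gauge of $N$. Therefore $N$ contains every vector of $\A^{gh}$ of norm less than $\lambda(g,h)$. Taking suprema in (iii) now gives
$$\lambda(g,h)\,\lambda(gh,k)=\lambda(h,k)\,\lambda(g,hk).$$
We have $\lambda(g,e)=\lambda(e,g)=1$. Also $\lambda(h,h^{-1})<\infty$, because $\Gamma_{h^{-1}}$ is a multiple of $\Gamma_h^\vee$. Putting $k=h^{-1}$ shows that all $\lambda(g,h)$ are finite.

Thus $\lambda$ is a $2$-cocycle with values in $\R_{>0}$. Since $H^2(H,\R)=H^1(H,\R)=0$, there is exactly one rescaling of the $\Gamma_g$ with $\lambda=1$. After it, $\lambda(h,h^{-1})=1$ and Step~1 give $\Gamma_{h^{-1}}=\Gamma_h^\vee$.

Finally, take $b\in\Gamma_g$ of norm $1$ and lowest degree. By Step~2, the $\OO$-span of the $v_nb$, $v\in V_\OO$, contains all vectors of norm less than $1$. By~(\ref{huang}) and $R(\rho)b=b$, the operator $R(\rho)$ maps this span into $\Gamma_g$. Hence it preserves $\Gamma_g$. \eop

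Condition (iii) is a statement about coverings of $X={\bf P}^1\setminus\{0,1,\infty\}$. Call a connected finite unramified covering of $X(\C)$ {\it good\/} if it extends to a finite \'etale covering of $X$ over $\OO\cap\overline{\Q}$. In this case its normalization over ${\bf P}^1$ is smooth with irreducible special fibre. Suitable roots of $x$ and of $y=(1-x)/x$ are local parameters along the cusps over $0$ and $1$ (\cite{SGA1}, XIII.5.5; \cite{Fu69}, Theorem~3.3).

Let $f\neq0$ be an algebraic function on a good covering with poles only at the cusps. A constant multiple of $f$ is regular on the \'etale model and has nonzero reduction. Its expansion at any cusp then has coefficients in $\OO$, and is nonzero modulo $\m$ because the special fibre is irreducible and reduced. Therefore {\it the supremum of the absolute values of the coefficients of $f$ is the same at all cusps.}

We apply this to
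\begin{equation}\label{four}
f(x)=d\bigl(\Y(a,1)\Y(b,x)b'\bigr)=d\bigl(\Y(\Y(a,1-x)b,x)b'\bigr).
\end{equation}
The coefficients of $f$ in powers of $x$ are the numbers on the left of (iii). Up to a factor $(1+y)^r$ with $r\in\Z_{(p)}$, which is a unit of $\OO[[y]]$, the coefficients in powers of $y$ are those on the right. So (iii) holds whenever $f$ lives on a good covering. In particular, it holds in every vertex operator algebra or superalgebra, where $f$ is rational.

Let ${\mathcal Z}(G)$ be the category of $G$-graded $G$-modules in which $k\in G$ maps degree $g$ to degree $kgk^{-1}$. Its braiding is $u\otimes v\mapsto gv\otimes u$ and its twist is $\theta u=gu$, for $u$ of degree $g$. Moving $x$ while $0$ and $1$ stay fixed maps $\pi_1(X)$ to the pure braid group on three strands.

\begin{lemma}\label{braid}
If $p\nmid|G|$, there is a good covering of $X$ whose fundamental group acts trivially on $M_1\otimes M_2\otimes M_3$ for all objects $M_i$ of ${\mathcal Z}(G)$.
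\end{lemma}

\pf Let $F$ be the free group on $x_1,x_2,x_3$ and put $x_4=x_1x_2x_3$. A pure braid $\beta$ acts on $F$ by $x_i\mapsto w_ix_iw_i^{-1}$, $i\leq3$, and fixes $x_4$. By the formula for the braiding, the words $w_i$ can be chosen such that
$$\beta(u_1\otimes u_2\otimes u_3)=\phi(w_1)u_1\otimes\phi(w_2)u_2\otimes\phi(w_3)u_3,$$
where $\phi:F\to G$ sends $x_i$ to the $G$-degree of $u_i$.

Let $\widehat F$ be the prime-to-$p$ completion of $F$, and let $K$ be the intersection of the kernels of all continuous homomorphisms $\widehat F\to G$. For $i\leq 4$, the centralizer of $x_i$ in $\widehat F$ is the closure of $\langle x_i\rangle$ (\cite{RZ10}, Theorem~9.1.12). By compactness there is an open normal subgroup $K'\subset K$ such that every element commuting with $x_i$ modulo $K'$ lies in $\langle x_i\rangle K$.

The group $Q=\widehat F/K'$ has order prime to $p$. The Hurwitz space of $Q$-coverings of ${\bf P}^1$ branched at $0,x,1,\infty$ is finite \'etale over $X$ over the ring $\Z[1/|Q|]$ (\cite{RW06}, Section~4). Hence the stabilizer $\pi'\subset\pi_1(X)$ of the conjugacy class of the projection $F\to Q$ belongs to a good covering.

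For $\beta\in\pi'$ there is a $\gamma\in F$ such that, modulo $K'$, the element $\gamma^{-1}w_i$ commutes with $x_i$ for $i\leq3$ and $\gamma$ commutes with $x_4$. Thus $w_i\equiv x_4^{e_4}x_i^{e_i}$ modulo $K$ for some integers $e_i$, and $\beta$ acts as $\theta^{e_4}\circ(\theta^{e_1}\otimes\theta^{e_2}\otimes\theta^{e_3})$. So $\pi'$ acts through a finite abelian group of exponent dividing $|G|$. A Galois covering of degree prime to $p$ of a good covering is good, by Grothendieck's specialization theorem (\cite{SGA1}, XIII.2.12). The kernel of the action of $\pi'$ therefore has the required property. \eop

\noindent{\bf Proof of Theorem~\ref{orb}.\ \,} Let $V'$ be an orbifold of $V$ by $G$. The category of $V^G$-modules is a twisted version of ${\mathcal Z}(G)$, in which $V$ is the algebra of functions on $G$~\cite{DNR21,Mc21a}. The extension $V'$ is a Lagrangian algebra in this category~\cite{HKL15}. Such algebras are classified by a subgroup of $G$ together with a trivialization of the twist on it~\cite{DS17}. After replacing $G$ by this subgroup, we may assume that the category is ${\mathcal Z}(G)$ and that $V'$ is the group algebra $\C[G]$.

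Let $\A$ be the tensor product of these two algebras. As an object of ${\mathcal Z}(G)$ it has a basis $[x,y]$, $x,y\in G$, where $[x,y]$ has $G$-degree $y$, and
$$k[x,y]=[kx,kyk^{-1}],\qquad [x,y]\cdot[x',y']=\delta_{x,x'}[x,yy'].$$
The subobjects $\A^g$ spanned by the $[x,xgx^{-1}]$ satisfy $\A^g\A^h=\A^{gh}$ and $\A^e=V$. The algebra automorphisms $[x,y]\mapsto[xk^{-1},y]$ extend the action of $G$ on $V$ and permute the $\A^g$. Their fixpoint algebra is $V'$.

We now view $\A$ as a $V^G$-module and its multiplication as an intertwining operator $\Y$, and check the hypotheses of Lemma~\ref{extension}. Each $\A^g$ is a simple module for the algebra $V$, hence an irreducible twisted module for an element of $G$~\cite{Mc21a}. So Lemma~\ref{twisted} gives (i).

The multiplication $V\otimes\A\to\A$ is unchanged by the braiding. The morphism $\A\otimes\A\to V^G$, obtained by following the multiplication with $[x,y]\mapsto\delta_{y,e}/|G|$, is changed by the braiding only by $\theta^{-1}$ in the first factor. Since $\theta=e^{2\pi iL_0}$, this gives (ii).

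Associativity of $\A$ gives~(\ref{four}). The function $f$ has regular singularities at $0,1,\infty$, and its monodromy is given by the braiding~\cite{Hu05}. By Lemma~\ref{braid} it lives on a good covering, which gives (iii).

The lattice $\Gamma=\bigoplus_g\Gamma_g$ of Lemma~\ref{extension} is $G$-invariant by its uniqueness. Since $|G|$ is a unit, $\Gamma^G$ is an orthogonal direct summand. It is therefore a good form of $V'$. \eop

\section{Toral orbifolds}\label{toral}

Lattice vertex operator algebras have automorphisms of every prime order. We show that those lying in a torus never create a bad prime.

\begin{theorem}\label{torus}
A good prime $p$ of a self-dual vertex operator algebra $V$ is a good prime of every toral orbifold $V'$ of $V$.
\end{theorem}

\pf Let $\h\subset V_1$ be the Cartan subalgebra in question and $W$ its commutant. Then $W$ is regular, and there is an even positive definite lattice $\Lambda$ spanning $\h$ such that
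$$V=\bigoplus_{\gamma\in\Lambda^*/\Lambda}W_\gamma\otimes V_{\Lambda+\gamma}.$$
The $W_\gamma$ are simple currents and are all the irreducible $W$-modules~\cite{Ms14,CKLR19,HM20}.

Choose a total order on the group $\Lambda^*$ and filter $V$ by the eigenvalues of $\h$. The associated graded of a good form is again closed under products and stable under the $R(\rho)$. It is unimodular, because the orthogonal complement of the part with eigenvalues $\geq\gamma$ is the part with eigenvalues $>-\gamma$. So we may assume that $V_\OO$ is graded by $\Lambda^*$.

For $\alpha\in\Lambda$, the vector $e^\alpha$ spans the space of eigenvalue $\alpha$ and degree $(\alpha,\alpha)/2$. Hence $\|e^\alpha\|\,\|e^{-\alpha}\|=1$. Together with $\|e^{\alpha+\beta}\|\leq\|e^\alpha\|\,\|e^\beta\|$, this shows that $\alpha\mapsto\|e^\alpha\|$ is a homomorphism. After applying an element of the torus ${\rm Hom}(\Lambda^*,\C^\times)$ it is trivial, so $V_{\Lambda,\OO}\subset V_\OO$.

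The lattice $\h\cap V_\OO$ is unimodular and contains $\Lambda$. Its elements have eigenvalues in $\OO$ on $V$, so it is contained in $\Lambda\otimes\OO$. Thus
\begin{equation}\label{det}
p\nmid\det\Lambda.
\end{equation}
Lemma~\ref{split} below, applied to the orthogonal summand $V_\OO\cap(W\otimes V_\Lambda)$, shows that $W_\OO=W\cap V_\OO$ is a good form of $W$. Intersecting $V_\OO$ with $W_\gamma\otimes e^\gamma$ gives a $W_\OO$-stable $\OO$-lattice in each $W_\gamma$.

The orbifold $V'$ contains $W\otimes V_{\Lambda_0}$ for some $\Lambda_0\subset\Lambda$ of finite index. So it is the simple current extension belonging to an isotropic subgroup $I=I^\perp$ of the fusion group $\Lambda^*/\Lambda\times\Lambda_0^*/\Lambda_0$. By~(\ref{det}), the $p$-part of $I$ lies in the second factor. It defines an even lattice $\Lambda'\supset\Lambda_0$ with $p\nmid\det\Lambda'$.

Then $V'$ is a simple current extension of $W\otimes V_{\Lambda'}$, which has the good form $W_\OO\otimes V_{\Lambda',\OO}$. Every summand $W_\gamma\otimes V_{\Lambda'+\delta}$ of $V'$ has an $\OO$-lattice stable under this form. By Lemma~\ref{admissible} it has an admissible one, and Lemma~\ref{extension} yields a good form of $V'$. \eop

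\begin{lemma}\label{split}
Suppose that a good form $\Gamma$ of $W\otimes U$ contains $\one\otimes U_\OO$ for a unimodular form $U_\OO$ of $U$. Then $\Gamma=W_\OO\otimes U_\OO$ for a good form $W_\OO$ of $W$. The same holds for superalgebras.
\end{lemma}

\pf Put $W_\OO=\{w : w\otimes\one\in\Gamma\}$. Let $b_i$ be a homogeneous basis of $U_\OO$ with dual basis $b^i$. The adjoint $X_i$ of $b^i_{-1}$ is an $\OO$-combination of modes of $U_\OO$. It satisfies $X_ib_j=\delta_{ij}\one$ whenever $\deg b_j\leq\deg b_i$.

Let $\sum_jw_j\otimes b_j\in\Gamma$ and take $b_i$ of maximal degree with $w_i\neq0$. Applying $X_i$ gives $w_i\in W_\OO$, hence $w_i\otimes b_i\in\Gamma$. By induction, $\Gamma=W_\OO\otimes U_\OO$. The orthogonal summand $W_\OO\otimes\one$ is unimodular. It contains the Virasoro element of $W$, which is the difference of those of $W\otimes U$ and $U$. It inherits the remaining properties from $\Gamma$. \eop

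\noindent{\bf Remark:} Non-toral automorphisms of order $p$ can make $p$ bad. For $p\geq5$, consider the orbifold of $V_{E_8}^{\otimes p}$ obtained by adjoining the twisted sectors of a cyclic permutation. These have conformal weight $(p^2-1)/(3p)>1$. So its degree one Lie algebra is $E_8$ at level $p$, and $\Lambda=\sqrt p\,E_8$ violates~(\ref{det}).

\section{Extremal vertex operator algebras and superalgebras}\label{extremal}

\begin{theorem}\label{main}
Let $V\in\K(S)$ have central charge $c>0$. Then every prime outside $S$ is a good prime of $V$. Moreover:
\begin{itemize}
\item[(a)] If $\mu(V)>2$, then $S$ contains all prime divisors of $c$.
\item[(b)] If $\mu(V)>4$, then $S$ contains all prime divisors of $5c+22$.
\item[(c)] If $\mu(V)>N=(r-1)(s-1)$, then $S$ contains all primes $p>N$ dividing the numerator of $c-c_{r,s}$.
\end{itemize}
\end{theorem}

\pf All primes are good for the $V_\Lambda$ with $\Lambda$ unimodular. The first statement follows by induction from Theorems~\ref{orb} and~\ref{torus}. The others follow from Theorem~\ref{kac}, since $c$ is divisible by $8$. \eop

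Table~\ref{primes} lists the resulting primes for the first cases of Witten's proposal.

\begin{table}[ht]
\caption{Primes which $S$ must contain if $\K(S)$ contains an extremal vertex operator algebra of central charge $c$}\label{primes}
$$\begin{array}{r|c|l}
c & \mu & \hbox{primes}\\\hline
48 & 3 & 2,\ 3\\
72 & 4 & 2,\ 3\\
96 & 5 & 2,\ 3,\ 251\\
120 & 6 & 2,\ 3,\ 5,\ 311\\
144 & 7 & 2,\ 3,\ 7,\ 41,\ 53,\ 269\\
168 & 8 & 2,\ 3,\ 7,\ 67,\ 311,\ 431\\
192 & 9 & 2,\ 3,\ 107,\ 311,\ 353,\ 383,\ 491
\end{array}$$
\end{table}

\begin{cor}
If $S$ is finite, only finitely many central charges occur among the $V\in\K(S)$ with $\mu(V)>4$. In particular, only finitely many occur among the extremal members of $\K(S)$.
\end{cor}

\pf The largest prime divisor of $c\,(5c+22)$ tends to infinity with $c$~\cite{Pl18}. \eop

We turn to neighbours in the sense of~\cite{Ho08}. A self-dual superalgebra is a neighbour of a self-dual vertex operator algebra $W$ if, for an involution $\sigma$, its even part is $W^{\langle\sigma\rangle}$ and its odd part is the half-integral part of $W(\sigma)$. Two vertex operator algebras with a common neighbour are orbifolds of each other by groups of order $2$. Even parts are assumed to be regular and positive.

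Let $F$ be the superalgebra of one free fermion. We say that a self-dual superalgebra $V$ is an {\it iterated neighbour of a lattice\/} if, for some $m\geq0$, the superalgebra $V\otimes F^{\otimes m}$ is joined to a self-dual lattice vertex operator algebra by a chain of neighbours. Vertex operator algebras are included.

\begin{theorem}\label{neighbour}
Let $V$ be an iterated neighbour of a lattice, of central charge $c>0$. Then $\mu(V)\leq4$, and $\mu(V)\leq2$ unless $c$ is a power of $2$.

In particular, $V$ is not an extremal vertex operator algebra with $c\geq48$, $c\neq64$. Nor is it an extremal $N\!=\!1$ supersymmetric superalgebra in the sense of\/~{\rm\cite{Ho08}} with $c=12k\geq48$.
\end{theorem}

\pf We may assume $V_{1/2}=0$, so that $c\geq 8$ by~\cite{Ho08}. Let $p$ be odd. We claim that $p$ is a good prime of the even part $V_{(0)}$. If $V\in\K(\{2\})$, this is part of Theorem~\ref{main}.

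Otherwise $V\otimes F^{\otimes m}$ is a neighbour of some $W\in\K(\{2\})$. By Lemmas~\ref{invariant} and~\ref{twisted}, its even part has a good form and its odd part has an admissible lattice. Lemma~\ref{extension} gives a good form of $V\otimes F^{\otimes m}$. The degree $\frac12$ part of this form has an orthonormal basis, which generates a unimodular form of $F^{\otimes m}$. The claim follows from Lemma~\ref{split}.

If $\mu(V_{(0)})>2$, Theorem~\ref{kac}(a) shows that the integer $2c$ is a power of $2$. This applies when $\mu(V)>2$. It also applies to an extremal $N\!=\!1$ superalgebra with $c\geq48$, since there $V_1=0$ and $V_2=\C\omega$. If $\mu(V)>4$, then $c=2^a$ with $a\geq3$, and $5c+22=2\,(5\cdot2^{a-1}+11)$ has an odd prime divisor. This contradicts Theorem~\ref{kac}(b). \eop

The same bounds hold in all of $\K(\{2\})$. The example proposed in~\cite{KRR24} has $c=128$ and $\mu=4$, so it would attain them.

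\medskip

An isometry of prime order $p$ of a lattice of rank $c$ has $p\leq c+1$, and for the monster acting on $V^\natural$ one has $p<3c$. Extremal vertex operator algebras eventually need larger primes.

\begin{theorem}\label{large}
For every $C$ there is a $c_0$ such that each extremal self-dual vertex operator algebra of central charge $c>c_0$ has a bad prime $p>Cc$. Thus it does not lie in $\K(S)$ if all primes in $S$ are at most $Cc$.
\end{theorem}

\pf Let $C\geq1$ and suppose that the statement fails for arbitrarily large $c$. Let $s$ run through the odd integers with $3\leq s\leq[c/24]+1$. Their number is $M=c/48+O(1)$. We have
$$c-c_{2,s}=n_s/s,\qquad n_s=3s^2+(c-13)s+12,\qquad 12n_s=(6s+c-13)^2-D,$$
where $D=(c-1)(c-25)$. By Theorem~\ref{kac}(c), no $n_s$ has a prime divisor larger than $Cc$. For $c>50$ the number $D=(c-13)^2-144$ is not a square. So the Kronecker symbol $\chi=(D/\,\cdot\,)$ is a non-principal character modulo $D$.

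A prime $p>3$ with $\chi(p)=-1$ divides no $n_s$. If $p>3$ and $\chi(p)=1$, the $s$ with $p^j\mid n_s$ lie in two classes modulo $p^j$. If $p>3$ divides $D$, they lie in at most one class modulo $p$ for $j\leq2$, and in at most two classes modulo $p^{\lceil j/2\rceil}$ in general. In both cases the exponent of $p$ in $\prod_sn_s$ is at most
$$M\bigl(2/p+O(p^{-2})\bigr)+O(\log c/\log p).$$
For $p=2,3$ it is $O(c)$ in the same way. Let $\Sigma$ be the sum of $(\log p)/p$ over the primes $p\leq c$ with $\chi(p)=-1$. The estimates of Mertens and Chebyshev give
$$2M\log c-O(c)\ \leq\ \sum_s\log n_s\ \leq\ 2M(\log c-\Sigma)+O_C(c).$$
Hence $\Sigma$ is bounded in terms of $C$.

Fix $y\geq2$ and put $Q=D\prod_{p\leq y}p$ and $\delta=\varphi(Q)/Q$, so that $\delta\gg_y1/\log\log c$. By the estimate of Burgess~\cite{Bu63}, the sum of $\chi(n)$ over the $n\leq c$ prime to $Q$ is $O(c^{1/2}Q^{3/16+\epsilon})=o(\delta c)$. So $(\frac12+o(1))\delta c$ of these $n$ have $\chi(n)=-1$. Each of them has a prime divisor $p>y$ with $\chi(p)=-1$.

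A prime $p\leq\sqrt c$ accounts for at most $(1+o(1))\delta c/p$ of them. The larger primes together account for at most $2c\,\Sigma/\log c=o(\delta c)$. Thus $\frac12\leq\Sigma/\log y+o(1)$, which is false for $y$ large in terms of $C$. \eop

\noindent{\bf Remark:} Theorems~\ref{kac} and~\ref{orb} can be tested on the fixpoint algebra of the monster in $V^\natural$, which has minimal weight $12$. The numerators of $24-c_{r,s}$ with $(r-1)(s-1)\leq10$ contain the primes $71$, $47$, $59$, $41$ and $31$. All of them divide the order of the monster, as they must. In degree $12$ the primes $193$, $233$ and $331$ appear, which do not. This explains why the minimal weight cannot exceed $12$.

\medskip

\noindent{\bf Problem:} Is there a constant $C$ such that all bad primes of a self-dual vertex operator algebra of central charge $c$ are at most $Cc$? By Theorem~\ref{large}, this would imply that extremal vertex operator algebras exist for only finitely many central charges.

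\end{document}
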